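# Manifolds modelled on $C^\infty(S^1)$ are classified up to diffeomorphism by their homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loop spaces, diffeomorphism groups of closed manifolds, and spaces of embeddings and of metrics are all modelled on the Fréchet space $s\cong C^\infty(S^1)$. We prove that every separable metrizable smooth manifold modelled on $s$ is diffeomorphic to an open subset of $s$. Every homotopy equivalence between two such manifolds is homotopic to a diffeomorphism, and the diffeomorphism group of such a manifold is weakly equivalent to its monoid of homotopy equivalences. This extends the theorems of Burghelea–Kuiper and Eells–Elworthy from Hilbert manifolds to manifolds of smooth maps. No tameness hypothesis is needed.

## 1. Introduction

Let $K$ be a closed manifold of positive dimension. Expansion in eigensections of a Laplacian identifies the smooth sections of any vector bundle of positive rank over $K$ with the space $s$ of rapidly decreasing sequences. Thus the basic manifolds of global analysis are all modelled on $s$. We classify such manifolds up to diffeomorphism.

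### Previous results

* **Hilbert manifolds.** Separable smooth Hilbert manifolds are diffeomorphic to open subsets of $\ell^2$, and are classified up to diffeomorphism by homotopy type. This is due to Burghelea–Kuiper [BK], Moulis [Mo] and Eells–Elworthy [EE]. There are versions for certain Banach manifolds [EE, El]. The proofs rely on the inverse function theorem and on the existence theorem for ordinary differential equations. Both fail in Fréchet spaces. Passing to Sobolev completions does not help, since a diffeomorphism of completions need not preserve smooth maps.

* **Fréchet manifolds up to homeomorphism.** Anderson–Schori [AS] and Henderson [He1] proved the corresponding topological theorems; see also [BP, Ch]. These are the results used to describe diffeomorphism groups in, for example, [HKMR, §2.1] and [BY]. They give homeomorphisms only.

* **Fréchet manifolds up to smooth homotopy.** Kihara [Ki] proved, for a class of manifolds that includes ours, that spaces of smooth and of continuous maps are weakly equivalent. In particular, homotopy equivalent manifolds are smoothly homotopy equivalent.

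To my knowledge, neither the smooth open embedding theorem nor the diffeomorphism classification was known for manifolds modelled on $s$.

### The new result

Call a real Fréchet space *admissible* if it is separable and its topology is defined by Hilbertian seminorms, that is, seminorms coming from positive semidefinite inner products. All nuclear Fréchet spaces are admissible. For admissible $F$, let $s(F)$ be the admissible space of sequences $z=(z_0,z_1,\dots)$ in $F$ for which
$$\|z\|_{p,k}^2=\sum_j(1+j)^{2k}p(z_j)^2<\infty$$
for all $k\ge 0$ and all continuous Hilbertian seminorms $p$.

**Throughout, $E=s(F)$ with $F\neq0$ admissible.** The main case is $E=s=s(\mathbb R)$. Another is $C^\infty(\mathbb R^n)\cong s^{\mathbb N}$. An *$E$-manifold* is a separable metrizable smooth manifold modelled on $E$.

**Main Theorem.** *Let $M$ and $N$ be $E$-manifolds.*

**(a)** *$M\times E$ is diffeomorphic to $M$.*

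**(b)** *$M$ is diffeomorphic to an open subset of $E$. More generally, every continuous map $M\to N$ is homotopic to a diffeomorphism onto an open subset.*

**(c)** *Every homotopy equivalence $M\to N$ is homotopic to a diffeomorphism.*

**(d)** *Homotopic diffeomorphisms $M\to N$ are smoothly isotopic. Moreover, the natural map*
$$S^{\mathcal D}\operatorname{Diff}(M)\longrightarrow \operatorname{Sing}\operatorname{hAut}(M)$$
*is a weak equivalence.*

Here $\operatorname{Diff}(M)$ is the diffeological group whose plots are the smooth families of diffeomorphisms. The functor $S^{\mathcal D}$ is the smooth singular complex of [Ki], and $\operatorname{hAut}(M)$ is the space of continuous self-homotopy equivalences.

Every separable metrizable topological $\ell^2$-manifold is homeomorphic to an open subset of $E$. The homotopy types of these manifolds are exactly those of countable CW complexes [He1, BP]. Hence:

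**Corollary 1.** *Every separable metrizable topological $\ell^2$-manifold has exactly one smooth structure modelled on $E$, up to diffeomorphism. Diffeomorphism classes of $E$-manifolds correspond bijectively to homotopy types of countable CW complexes.*

**Corollary 2.** *Let $K$ be closed and $X$ second countable, both of finite positive dimension.*

1. *$C^\infty(K,X)$, $\operatorname{Emb}(K,X)$ and $\operatorname{Diff}(K)$ are diffeomorphic to open subsets of $s$.*
2. *The diffeomorphism type of $C^\infty(K,X)$ depends only on the homotopy types of $K$ and $X$. In particular, homotopy equivalent manifolds of positive dimension have diffeomorphic smooth loop spaces.*
3. *There are diffeomorphisms $\operatorname{Diff}(S^2)\cong O(3)\times s$ and $\operatorname{Diff}(S^3)\cong O(4)\times s$.*
4. *The space of positive scalar curvature metrics on a closed connected orientable $3$-manifold is empty or diffeomorphic to $s$.*

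*Proof.* These are $s$-manifolds; see [KM, §§42–45] and [Ki, §11.4]. Item 1 is (b). For the others, apply (c), using the weak equivalence $C^\infty(K,X)\to C^0(K,X)$, the theorems of Smale [Sm] and Hatcher [Ha], and that of Bamler–Kleiner [BaK]. Weak equivalences suffice, by (F3) below. ∎

The theorem does not cover arbitrary Fréchet model spaces, or Silva or LF model spaces. We do not assert that the diffeomorphisms are tame.

### Method

Section 3 follows the variable-product scheme of Anderson and Schori [AS]. Two ingredients make it smooth. First, rapid decay allows a coordinate to be moved to infinity smoothly in finite time; a similar phenomenon underlies the retracts of varying dimension in polyfold theory [HWZ]. Second, a monotone cutoff reduces the inversion of our maps to one scalar equation.

Section 4 adapts Henderson's microbundle argument [He2], after constructing local additions without an inverse function theorem.

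Sections 5 and 6 straighten path spaces by an ordinary differential equation that reduces to a scalar Volterra equation. We then use Eilenberg swindles, in the manner of Kuiper [Ku] and Wong [Wo].

## 2. Conventions and elementary lemmas

Smoothness is meant in the Michal–Bastiani sense. On Fréchet spaces this is equivalent to mapping smooth curves to smooth curves [KM]. A *manifold* is separable, metrizable and modelled on an admissible space. The symbol $\cong$ means diffeomorphism, or linear isomorphism for vector spaces. An *open embedding* is a diffeomorphism onto an open set.

A *family of diffeomorphisms* $\varphi_b:M\to N$, $b\in B$, is a diffeomorphism $B\times M\to B\times N$ over $B$. Two families are *isotopic* if they are the restrictions to $B\times 0$ and $B\times 1$ of a family over $B\times\mathbb R$.

Put $I=[0,1]$, $V=C^\infty(I,E)$ and $V_0=\{\omega\in V:\omega(0)=\omega(1)=0\}$. Recall that $s(F)=s\hat\otimes F$ and
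$$s\cong s\times \mathbb R\cong s\times s\cong s\hat\otimes s\cong C^\infty(I);$$
see [MV]. Since also $V\cong E\times E\times V_0$, we get
$$E\cong E\times\mathbb R\cong E\times E\cong s(E)\cong V\cong E\times V_0. \tag{1}$$

We use the following known facts.

**(F1)** Every open cover of a manifold admits a subordinate countable, locally finite, smooth partition of unity [KM, 16.10]. This applies because squares of Hilbertian seminorms are smooth.

**(F2)** For manifolds $M,N$, the map $S^{\mathcal D}C^\infty(M,N)\to\operatorname{Sing}C^0(M,N)$ is a weak equivalence [Ki, Theorem 1.1]. The hypotheses hold by (F1) and because the models are Fréchet. In particular, continuous maps are homotopic to smooth maps, and homotopic smooth maps are smoothly homotopic.

**(F3)** A weak homotopy equivalence between manifolds is a homotopy equivalence [Pa].

**(F4)** Let $\Phi(x,u)$ be smooth, with $x$ in a Fréchet space and with $u$ and $\Phi(x,u)$ in a Banach space. Near a zero at which $\partial_u\Phi$ is invertible, the zero set is the graph of a smooth function $u(x)$ [Hi, Gl].

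We also use the exponential law for $C^\infty(I,\cdot)$ and the smoothness of superposition operators on $C^k(I,\cdot)$, $0\le k\le\infty$; see [GN].

Fix a smooth nonincreasing $\chi:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\beta=1-\chi$. Since $\sum_{i\ge1}1/(2i^2)<1$, any partition of unity $(\lambda_i)_{i\ge1}$ has the property
$$\text{at every point, }\ 4i^2\lambda_i>2\ \text{ for some } i. \tag{2}$$

In the next four lemmas, $B,X,Y$ are manifolds and $G,G'$ are admissible spaces.

**Lemma 2.1.** *For every open neighbourhood $O$ of $B\times0$ in $B\times G$ there is an open embedding $B\times G\to O$ over $B$ that fixes $B\times 0$. In particular, every manifold is covered by charts onto its whole model space.*

*Proof.* Choose a partition of unity $(\lambda_i)$ on $B$ and Hilbertian seminorms $p_i$ with $\operatorname{supp}\lambda_i\times\{p_i<1\}\subset O$. Put $q_b=\sum\lambda_i(b)p_i^2$. The map $(b,v)\mapsto(b,v/\sqrt{1+q_b(v)})$ is a diffeomorphism onto $\{q_b(v)<1\}\subset O$. ∎

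A *cozero set* is a set $\{\varepsilon>0\}$, where $\varepsilon$ is a smooth function with values in $[0,1]$.

**Lemma 2.2.** *If $O\subset X$ is open, then $O\times\mathbb R$ is diffeomorphic over $X$ to a cozero set in $X\times\mathbb R$.*

*Proof.* We may assume $O\ne X$. By (F1) there is a smooth $h:O\to\mathbb R$ with $h(x)\ge1/\operatorname{dist}(x,X\setminus O)$. Let $\alpha:\mathbb R\to[0,1]$ be smooth and positive exactly on $(0,\infty)$. Extend $\alpha(r-h(x))$ by zero to $X\times \mathbb R$. The extension vanishes near every $(x,r)$ with $x\notin O$, so it is smooth. Its cozero set is $\{x\in O,\ r>h(x)\}\cong O\times\mathbb R$. ∎

Let $A\subset X$. A collection of germs of smooth maps $X\to Y$, one at each point of $A$, is *coherent* if each germ has a representative that also represents the given germs at all nearby points of $A$.

**Lemma 2.3.** *Coherent germs are the germs of one smooth map $f$ defined on a neighbourhood of $A$. If the germs are invertible and $f|_A$ is a topological embedding, then $f$ is an open embedding on a smaller neighbourhood.*

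*Proof.* Choose representatives on open sets, each representing the given germs at all points of $A$ in its domain. Choose a locally finite closed cover $(C_i)$ of the union of these sets, with $C_i$ in the domain of a representative $f_i$. Consider the set of points $x$ at which all $f_i$ with $x\in C_i$ have the same germ. It is open and contains $A$. On it, putting $f=f_i$ on $C_i$ defines the required map.

In the second case the inverse germs are coherent along $f(A)$, and so glue to a map $g$. On a neighbourhood of $A$, the map $f$ is a local diffeomorphism and $gf=\mathrm{id}$. ∎

For an open neighbourhood $O$ of $B\times0$ in $B\times G$, put
$$s(O)=\{(b,z)\in B\times s(G):(b,z_n)\in O\text{ for all }n\}.$$

**Lemma 2.4.** *The set $s(O)$ is open. If $f:O\to G'$ is smooth and $f(b,0)=0$, then $(b,z)\mapsto(f(b,z_n))_n$ is a smooth map $s(O)\to s(G')$.*

*Proof.* Openness follows from the compactness of $\{0,z_0,z_1,\dots\}$. Take a smooth curve $(b(t),z(t))$ in $s(O)$, with $t$ in a compact interval and $b(t)$ in a chart. For all large $n$,
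$$f(b(t),z_n(t))=\int_0^1d_2f(b(t),rz_n(t))\,z_n(t)\,dr .$$
Each $t$-derivative of the integrand is a finite sum of higher differentials of $f$, each having some derivative $z_n^{(l)}(t)$ as an argument. Multiply that argument by $n^k$. Since $n^kz_n^{(l)}\to0$ uniformly, the base point and all the arguments then stay in compact sets independent of $n$.

So $n^k\partial_t^m f(b(t),z_n(t))$ is bounded in $G'$, uniformly in $n$ and $t$, for all $k$ and $m$. Hence the image curve lies in $s(G')$ and is smooth there. ∎

## 3. Stability

**Theorem 3.1.** *Every manifold $M$ modelled on $E=s(F)$ is diffeomorphic to $M\times F$.*

Since $E\cong s(E)$, part (a) follows by taking $E$ in place of $F$.

### 3.1. Moving a coordinate to infinity

Fix a smooth nondecreasing $\vartheta:I\to[0,\pi/2]$, equal to $0$ near $0$ and to $\pi/2$ near $1$. For $t>0$ write $1/t=n+r$, with $n\ge0$ an integer and $r\in I$. Abbreviate $\vartheta(r)$ to $\vartheta$. Define a linear isomorphism $T_t:E\times F\to E$, $(x,y)\mapsto z$, by
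$$
\begin{aligned}
z_j&=x_j &&(j<n),\\
z_n&=x_n\sin\vartheta+(-1)^ny\cos\vartheta,\\
z_{n+1}&=x_n\cos\vartheta-(-1)^ny\sin\vartheta,\\
z_j&=x_{j-1} &&(j>n+1).
\end{aligned}
$$
The two definitions agree when $1/t$ is an integer, and $T_t$ is constant in $t$ near such values. So $T_t$ and $T_t^{-1}$ are jointly smooth for $t>0$.

For $t>0$ put $J_tx=T_t(x,0)$, and let $R_tz$ be the $E$-component of $T_t^{-1}z$. For $t\le0$ put $J_t=R_t=\mathrm{id}$. Then $R_tJ_t=\mathrm{id}$ for all $t$. The kernel of $R_t$ is $T_t(0\times F)$ for $t>0$, and is zero for $t\le0$.

**Lemma 3.2.** *The maps $(t,z)\mapsto J_tz$ and $(t,z)\mapsto R_tz$ are smooth on $\mathbb R\times E$.*

*Proof.* Let $0<t\le1$. The $j$-th coordinate of $J_tz-z$ vanishes for $j<n$. For $j\geq n$ it is a linear combination of the $z_i$ with $i\ge n$ and $|i-j|\le1$. The $l$-th derivatives of the coefficients are $O(t^{-2l})$. Since $1+i\ge1/t$ for $i\ge n$,
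$$\|\partial_t^l(J_tz-z)\|_{p,k}\le C_{k,l}\,t^m\|z\|_{p,k+m+2l}\qquad\text{for all } m.$$
The same holds for $R_t$. Both maps are linear in $z$, so all derivatives of $J_tz-z$ and $R_tz-z$ extend continuously by zero across $t=0$. ∎

### 3.2. A monotone cutoff

We use two foliations of $E\times(0,\infty)$ by curves. The *vertical curves* are $t\mapsto(z,t)$. The *damped curves* are $t\mapsto(\zeta_{x,y}(t),t)$, where
$$\zeta_{x,y}(t)=T_t(x,e^{-1/t}y),\qquad (x,y)\in E\times F.$$
The map $(x,y,t)\mapsto(\zeta_{x,y}(t),t)$ is a diffeomorphism $E\times F\times(0,\infty)\to E\times(0,\infty)$. We have $R_t\zeta_{x,y}(t)=x$. Also $\zeta_{x,y}(t)\to x$ as $t\downarrow0$, because each seminorm of $T_t(0,y)$ grows at most polynomially in $1/t$.

**Lemma 3.3.** *Let $O$ be an open neighbourhood of $E\times0$ in $E\times\mathbb R$. There is a smooth $\eta:E\times(0,\infty)\to[0,1]$ such that:*

1. *if $\eta(z,t)>0$, then $t<1$ and $(z,t)\in O$;*
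2. *$\eta=1$ on the part $t>0$ of some neighbourhood of $E\times0$;*
3. *$\eta$ is nonincreasing in $t$ along all vertical curves and all damped curves.*

*Proof.* Let $q=\|\cdot\|_{p,k}^2$, and let $a\in E$ be finitely supported. We claim that there are $C,\delta>0$ such that, for all $x$ and $y$,
$$e^{Ct}q(\zeta_{x,y}(t)-a)\ \text{ is nondecreasing on }(0,2\delta). \tag{3}$$

Use $\tau=1/t\in[n,n+1]$ as the variable, with $n$ beyond the support of $a$. Put
$$w=(1+n)^{2k},\quad \Delta=(2+n)^{2k}-w,\quad X=x_n,\quad Y=(-1)^ne^{-\tau}y .$$
Let $\langle\,,\rangle$ be the inner product of $p$. On this interval the function $\psi(\tau)=q(\zeta_{x,y}(1/\tau)-a)$ equals
$$c+w\big(p(X)^2+p(Y)^2\big)+\Delta\big(p(X)^2\cos^2\vartheta-\langle X,Y\rangle\sin2\vartheta+p(Y)^2\sin^2\vartheta\big),$$
where $c\ge0$ is constant. The last bracket is $p(X\cos\vartheta-Y\sin\vartheta)^2$, so $\psi\ge w\,p(X)^2$.

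Now $X'=0$, $Y'=-Y$, and $\cos^2\vartheta$ is nonincreasing. With $A=1+2\max\vartheta'$, this gives
$$\psi'\le-2w\,p(Y)^2+A\Delta\big(p(X)p(Y)+p(Y)^2\big).$$
Since $\Delta/w=O(1/n)$, we have $A\Delta\le w$ for large $n$. Then
$$\psi'\le-w\,p(Y)^2+A\Delta\,p(X)p(Y)\le\Big(\frac{A\Delta}{2w}\Big)^2w\,p(X)^2\le \frac{C}{\tau^{2}}\,\psi,$$
with $C$ independent of $x,y,n$. Hence $e^{C/\tau}\psi$ is nonincreasing for large $\tau$, which proves (3).

Finitely supported sequences are dense in $E$, and $E$ is Lindelöf. So we can choose countably many such data $(q_i,a_i,C_i,\delta_i)$ such that the sets $\{q_i(z-a_i)<1\}$ cover $E$ and
$$\{q_i(z-a_i)<2\}\times(0,2\delta_i)\subset O,\qquad \delta_i\le2^{-i}\quad(i\ge1).$$
Put
$$\chi_i(z,t)=\chi(t/\delta_i)\,\chi\big(e^{C_it}q_i(z-a_i)\big),\qquad \eta=1-\prod_i(1-\chi_i).$$
The product is locally finite on $t>0$, and property 1 is immediate. Near each point of $E\times0$ some $\chi_i$ equals $1$, which gives property 2. Each $\chi_i$ is nonincreasing along vertical curves, and also along damped curves by (3). This gives property 3. ∎

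### 3.3. Variable products

Call a map between subsets of manifolds smooth if it extends locally to smooth maps of the ambient manifolds. For a manifold $M$ and a smooth $\rho:M\to[0,1]$, define
$$M[\rho]=\{(x,w)\in M\times E:R_{\rho(x)}w=0\}.$$
The fibre over the *base point* $x$ is a copy of $F$ if $\rho(x)>0$, and a point otherwise. Thus $M[0]\cong M$ and $M[1]\cong M\times F$.

**Proposition 3.4.** *Let $\rho_0,\rho_1:E\to[0,1]$ be smooth, let $d$ be a continuous metric on $E$, and let $\delta>0$. There is a diffeomorphism $E[\rho_0]\to E[\rho_1]$ that is the identity over $\{\rho_0=\rho_1\}$ and moves base points by less than $\delta$.*

*Proof.* By Lemma 3.2, the conditions
$$|\partial_t\,\rho_0(R_tz)|<1,\qquad|\partial_t\,\rho_1(R_tz)|<1,\qquad d(z,R_tz)<\delta/2$$
define an open neighbourhood $O$ of $E\times0$. Take $\eta$ from Lemma 3.3. For $\rho\in\{\rho_0,\rho_1\}$ we construct a diffeomorphism $H_\rho:E[\rho]\to E$ from the hypersurface
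$$\Sigma=\{(z,t):t>0,\ \ \eta(z,t)\,\rho(R_tz)=t\}.$$

*Step 1: intersections with damped curves.* The function $t\mapsto\eta(\zeta_{x,y}(t),t)\rho(x)-t$ has derivative at most $-1$. It tends to $\rho(x)$ as $t\downarrow0$. So the damped curve meets $\Sigma$ exactly when $\rho(x)>0$, and then at a unique time $t(x,y)$. This time is smooth by (F4).

*Step 2: intersections with vertical curves.* For fixed $z$, the set $\{t:\eta(z,t)>0\}$ is an interval $(0,t_1)$, and $\eta(z,t_1)=0$. On this interval consider
$$t\longmapsto\rho(R_tz)-\frac{t}{\eta(z,t)}.$$
The first term has derivative less than $1$. The fraction has derivative at least $1$, since $\eta\le1$ and $\partial_t\eta\le0$. So the function has negative derivative. Its limits at the two ends are $\rho(z)$ and $-\infty$. Hence the vertical curve meets $\Sigma$ exactly when $\rho(z)>0$, and then at a unique time, which is smooth in $z$.

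Steps 1 and 2 show that $(x,y)\mapsto\zeta_{x,y}(t(x,y))$ is a diffeomorphism $\{\rho>0\}\times F\to\{\rho>0\}$.

*Step 3: definition of $H_\rho$.* The part of $E[\rho]$ over $\{\rho>0\}$ is parametrized diffeomorphically by
$$(x,y)\mapsto(x,w),\qquad w=T_{\rho(x)}(0,e^{-1/\rho(x)}y).$$
There put $H_\rho(x,w)=\zeta_{x,y}(t(x,y))$. Where $\rho(x)=0$, put $H_\rho(x,0)=x$. Then $H_\rho$ is a bijection, and it is a diffeomorphism over $\{\rho>0\}$.

*Step 4: smoothness where $\rho$ vanishes.* Let $\rho(x_0)=0$. We claim that near $(x_0,0)$ in $E[\rho]$,
$$H_\rho(x,w)=J_{\rho(x)}x+w. \tag{4}$$
This is clear if $\rho(x)=0$. Otherwise, at time $t=\rho(x)$ the damped curve passes through $(J_{\rho(x)}x+w,\rho(x))$. This point is close to $(x_0,0)$, so $\eta=1$ there, and the point lies on $\Sigma$. This proves (4), and so $H_\rho$ is smooth by Lemma 3.2.

For the inverse, note that $t-\rho(R_tz)$ vanishes at $(z,t)=(x_0,0)$ and has $t$-derivative $1$ there. By (F4), the equation $t=\rho(R_tz)$ has a smooth local solution $t=t(z)$ with $t(x_0)=0$. Put $x=R_tz$ and $w=z-J_tx$. Then $(x,w)$ lies in $E[\rho]$, depends smoothly on $z$, and equals $(x_0,0)$ at $z=x_0$. By (4), $H_\rho(x,w)=z$ for $z$ near $x_0$. Hence $H_\rho^{-1}$ is smooth near $x_0$.

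*Step 5: conclusion.* The same $\eta$ is used for $\rho_0$ and $\rho_1$, and $H_\rho(x,w)$ depends on $\rho$ only through the number $\rho(x)$. So $H_{\rho_1}^{-1}H_{\rho_0}$ is the identity over $\{\rho_0=\rho_1\}$. Since $\Sigma\subset O$, we have $d(H_\rho(x,w),x)<\delta/2$. This gives the bound on base points. ∎

*Proof of Theorem 3.1.* The space $M$ is metrizable and locally completely metrizable, so it has a complete compatible metric $d$. Choose charts $U_i\cong E$ and a locally finite partition of unity $(\lambda_i)_{i\ge1}$ with $\operatorname{supp}\lambda_i\subset U_i$. Put $\sigma_0=0$ and $\sigma_n=\lambda_1+\dots+\lambda_n$.

Apply Proposition 3.4 in $U_i$ and extend by the identity. This gives diffeomorphisms
$$h_i:M[\sigma_{i-1}]\to M[\sigma_i]$$
that are the identity over $\{\lambda_i=0\}$ and move base points by less than $2^{-i}$.

For $x\in M=M[0]$, the base points $x_n$ of $h_n\cdots h_1(x)$ converge. Their limit has an open neighbourhood $U$ meeting only finitely many of the sets $\operatorname{supp}\lambda_i$. Choose $n$ such that $x_n\in U$ and $U$ misses $\operatorname{supp}\lambda_i$ for all $i>n$. For $x'$ near $x$, the base point of $h_n\cdots h_1(x')$ also lies in $U$. Over $U$ we have $\sigma_n=1$, and all later $h_i$ are the identity. Thus the compositions $h_n\cdots h_1$ are locally eventually constant, and define a smooth map $M\to M[1]$.

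Near any point of $M[1]$, the maps $h_1^{-1}\cdots h_n^{-1}$ are defined and independent of $n$ for large $n$. They define a smooth map $M[1]\to M$. The two maps are mutually inverse, so $M\cong M[1]\cong M\times F$. ∎

## 4. Open embeddings

Fix charts $\phi_i:U_i\to E$ onto $E$ that cover $M$, and a locally finite partition of unity $(\lambda_i)_{i\ge1}$ with $\operatorname{supp}\lambda_i\subset U_i$.

**Lemma 4.1.** *There are an open set $U\subset E$ and smooth maps $j:M\to U$ and $r:U\to M$ with $rj=\mathrm{id}$.*

*Proof.* Define a smooth injection
$$j:M\to s(\mathbb R\times E)\cong E,\qquad j(x)=\big(\lambda_i(x),\lambda_i(x)\phi_i(x)\big)_{i\ge1}.$$
For $u=(t_i,v_i)_i$ put $a_i(u)=\beta(4i^2t_i)$. When $t_i>0$, define $C_i^u:U_i\to U_i$ by
$$C_i^u(y)=\phi_i^{-1}\big((1-a_i(u))\phi_i(y)+a_i(u)v_i/t_i\big).$$

Fix $x$, and let $S(x)$ be the finite set $\{i:\lambda_i(x)>0\}$. For all $u$ in a neighbourhood of $j(x)$:

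* $t_i>0$ for $i\in S(x)$;
* $a_i(u)=0$ for $i\notin S(x)$, because $\sup_ii^2|t_i|$ is a continuous seminorm;
* $a_{i_*}(u)=1$ for some fixed $i_*\in S(x)$, by (2).

Let $r_x(u)$ be the result of applying the maps $C_i^u$, $i\in S(x)$, to $x$ in increasing order of $i$. Since $C_i^{j(x)}(x)=x$, this is defined and smooth near $j(x)$, and $r_x(j(x))=x$.

These germs are coherent along $j(M)$. Indeed, if $j(x')$ is near $j(x)$, then $S(x')\supset S(x)$, and the additional indices contribute identity maps. The choice of starting point, $x$ or $x'$, is irrelevant because $C_{i_*}^u$ is constant. Lemma 2.3 now gives $r$. ∎

**Lemma 4.2.** *$M$ has a local addition. That is, there is an open embedding of a neighbourhood of the zero section of $TM$ into $M\times M$ of the form $(x,\xi)\mapsto(x,\exp_x\xi)$, with $\exp_x0=x$.*

*Proof.* For $x\in U_i$ define a diffeomorphism $e_i^x:T_xM\to U_i$ by
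$$e_i^x(\xi)=\phi_i^{-1}(\phi_i(x)+d\phi_i(\xi)).$$
For $x\in U_i\cap U_k$, the map $\Gamma_{ki}^x=(e_k^x)^{-1}e_i^x$ is defined near $0$, fixes $0$, and has the identity as its derivative there. Put
$$\Gamma^{x,t}_{ki}(\xi)=\int_0^1d\Gamma^x_{ki}(\theta t\xi)\,\xi\,d\theta=\begin{cases}t^{-1}\Gamma_{ki}^x(t\xi),&t\ne0,\\ \xi,&t=0.\end{cases}$$
This is jointly smooth in $(x,t,\xi)$ near $\xi=0$. As germs, $\Gamma^{x,t}_{lk}\Gamma^{x,t}_{ki}=\Gamma^{x,t}_{li}$ and $\Gamma^{x,t}_{ii}=\mathrm{id}$. In particular, these germs have jointly smooth inverses.

Given $x_0$, let $i_1<\dots<i_n$ be the indices with $x_0\in\operatorname{supp}\lambda_i$. Put $t_m=\lambda_{i_1}(x)+\dots+\lambda_{i_m}(x)$. Near $(x_0,0)$ define
$$\exp_x=e^x_{i_n}\circ\Gamma^{x,t_{n-1}}_{i_ni_{n-1}}\circ\dots\circ\Gamma^{x,t_1}_{i_2i_1}.$$
This gives an invertible germ $TM\to M\times M$.

At a nearby base point the list of indices can only become shorter. Deleting an index $i_m$ for which $\lambda_{i_m}$ vanishes locally does not change the germ:

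* if $m=1$, then $t_1=0$ and the rightmost factor is the identity;
* if $1<m<n$, then $t_m=t_{m-1}$ and two adjacent factors combine;
* if $m=n$, then $t_{n-1}=1$ and $e^x_{i_n}\Gamma^{x,1}_{i_ni_{n-1}}=e^x_{i_{n-1}}$.

So the germs are coherent along the zero section, and Lemma 2.3 applies. ∎

*Proof of part (b).* Take $j,r,U$ from Lemma 4.1.

First, $TM\times s(E)\cong M\times s(E)$ over $M$. To see this, let $P=dj_x\circ dr_{j(x)}$, a projection of $E$. Send $(\xi,z)\in T_xM\times s(E)$ to $z'$, where
$$z_0'=dj_x\xi+(1-P)z_0,\qquad z_n'=Pz_{n-1}+(1-P)z_n\quad(n\ge1).$$
The inverse is given by $\xi=dr_{j(x)}z_0'$ and $z_n=Pz'_{n+1}+(1-P)z'_n$. Both maps are smooth by Lemma 2.4. Pulling back along $r$ gives
$$r^*TM\times E\cong U\times E.$$

Next, $(x,v)\mapsto(j(x)+v,x)$ is a diffeomorphism $M\times E\to E\times M$. It carries $M\times0$ into the graph of $r$. By Lemma 4.2, the map $(u,x)\mapsto(u,\exp_{r(u)}^{-1}x)$ is an open embedding of a neighbourhood of that graph into $r^*TM$. With Lemma 2.1 we obtain an open embedding $M\times E\to r^*TM$. By part (a), we get an open embedding
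$$M\cong M\times E\times E\longrightarrow r^*TM\times E\cong U\times E\subset E\times E\cong E .$$
This proves the first assertion.

Together with Lemma 2.2 and part (a), it yields the following reduction.

**(R)** *Every $E$-manifold is diffeomorphic both to a cozero set $M'\subset E$ and to $M'\times E$. A map $B\times M'\times E\to N'\times E$ is determined up to homotopy by its **core** $B\times M'\to N'$, obtained by restricting to $B\times M'\times0$ and projecting.*

For the second assertion it now suffices, by (F2), to realize any smooth $f:M'\to N'$ as the core of an open embedding. The map $(m,v)\mapsto(f(m)+v,m)$ is an open embedding of $\{(m,v):f(m)+v\in N'\}$ into $N'\times E$. Precompose it with the embedding from Lemma 2.1. ∎

## 5. Bundles with contractible fibres

Let $B$ be a manifold and $\varepsilon:B\times E\to[0,1]$ a smooth function. Put $Q=\{\varepsilon>0\}$, with fibres $Q_b\subset E$. The set
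$$Q^I=\{(b,\gamma)\in B\times V:\gamma(I)\subset Q_b\}$$
is open. The *development* of $(b,\gamma)\in Q^I$ is the path $\gamma'/\varepsilon(b,\gamma)\in V$.

**Lemma 5.1.** *The map*
$$Q^I\to Q\times V,\qquad(b,\gamma)\mapsto\big(b,\gamma(0),\gamma'/\varepsilon(b,\gamma)\big)$$
*is a diffeomorphism. Let $g_{b,v}(x)$ be the endpoint of the path with initial point $x$ and development $v$. Then the maps $g_{b,v}$ are diffeomorphisms of $Q_b$. They and their inverses are jointly smooth in $(b,v,x)$, and $g_{b,0}=\mathrm{id}$.*

*Proof.* We must solve
$$\gamma'=\varepsilon(b,\gamma)\,v,\qquad\gamma(0)=x. \tag{5}$$
For $u\in C(I,\mathbb R)$ put $A_vu(t)=\int_0^tu(\theta)v(\theta)\,d\theta$. Under the substitutions $u=\varepsilon(b,\gamma)$ and $\gamma=x+A_vu$, equation (5) is equivalent to the scalar equation
$$u=\varepsilon(b,x+A_vu). \tag{6}$$
Every solution of (6) takes values in $[0,1]$.

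*Existence and uniqueness.* Fix $(b,x,v)$. The closed absolutely convex hull $C$ of $v(I)$ is compact. So
$$L=\sup\{|d_2\varepsilon(b,x+c)\,c'|:c,c'\in C\}<\infty .$$
For $u,\tilde u\in C(I,[0,1])$, both $A_vu(t)$ and $A_v\tilde u(t)$ lie in $C$. Their difference lies in $\big(\int_0^t|u-\tilde u|\big)C$. Hence
$$|\varepsilon(b,x+A_vu(t))-\varepsilon(b,x+A_v\tilde u(t))|\le L\int_0^t|u-\tilde u| .$$
Picard iteration gives a unique solution of (6) on all of $I$.

*Smooth dependence.* The map $(b,x,v,u)\mapsto u-\varepsilon(b,x+A_vu)$ is smooth with values in the Banach space $C(I,\mathbb R)$. Its $u$-derivative is the identity minus a Volterra operator with continuous kernel, so it is invertible. By (F4), $u$ depends smoothly on $(b,x,v)$. Therefore so does $\gamma\in C^0(I,E)$. By (5), smooth dependence in $C^k(I,E)$ implies smooth dependence in $C^{k+1}(I,E)$. So $\gamma$ depends smoothly on the data as an element of $V$.

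*The path stays in $Q_b$.* The function $u$ satisfies the linear equation $u'=(d_2\varepsilon(b,\gamma)v)\,u$. If $u(0)>0$, it is therefore positive throughout.

This proves the first assertion. Reversing time shows that $g_{b,v}^{-1}=g_{b,\bar v}$, where $\bar v(t)=-v(1-t)$. This proves the rest. ∎

**Theorem 5.2.** *Let $Q\subset B\times E$ be any open set such that $Q\to B$ is a smoothly locally trivial bundle with contractible fibres. Then $Q\times E\cong B\times E$ over $B$.*

*Proof.* By Lemma 2.2 and (1), we may replace $Q$ by $Q\times\mathbb R$ and assume that $Q$ is a cozero set.

*Step 1: a fibrewise contraction* (as in Dold [Do]). By (F2) the fibres are smoothly contractible. So $B$ is covered by open sets $B_i$ with smooth fibrewise homotopies $k_i^t$ of $Q|_{B_i}$, where $k_i^0=\mathrm{id}$ and $k_i^1$ is constant on each fibre. Take a subordinate partition of unity $(\lambda_i)$ and put $a_i=\beta(4i^2\lambda_i)$.

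Extend $k_i^{\,t a_i(b)}$ by the identity outside $B_i$, and form the locally finite composition
$$k^t=\cdots\circ k_2^{\,ta_2(b)}\circ k_1^{\,ta_1(b)} .$$
Then $k^0=\mathrm{id}$, and $k^1$ is constant on each fibre by (2). Its values form a smooth section. After a fibrewise translation, we may assume this is the zero section.

Let $c(b,x)\in V$ be the development of the path $t\mapsto k^{1-t}(b,x)$. Then $c$ is smooth and
$$g_{b,c(b,x)}(0)=x .$$

*Step 2: $Q$ is a factor of a trivial bundle.* Put
$$\Pi=\{(b,\gamma)\in Q^I:\gamma(0)=0\},\qquad \Omega=Q^I\cap(B\times V_0).$$
Lemma 5.1 gives $\Pi\cong B\times V$ over $B$. The map
$$Q\times_B\Omega\to\Pi,\qquad(b,x,\omega)\mapsto\big(b,\ t\mapsto g_{b,\,t\,c(b,x)}(\omega(t))\big)$$
is a diffeomorphism. Its inverse is given by $x=\gamma(1)$ and $\omega(t)=g_{b,\,t\,c(b,x)}^{-1}(\gamma(t))$.

So there is a diffeomorphism $\Theta:Q\times_B\Omega\to B\times V$ over $B$. After a fibrewise translation of the target, $\Theta$ preserves the zero sections.

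*Step 3: the swindle.* Apply $\Theta$ and $\Theta^{-1}$ term by term to rapidly decreasing sequences. By Lemma 2.4,
$$s(Q)\times_Bs(\Omega)\cong B\times s(V)\cong B\times E .$$
Shifting indices gives $Q\times_Bs(Q)\cong s(Q)$. Therefore, over $B$,
$$Q\times E\cong Q\times_Bs(Q)\times_Bs(\Omega)\cong s(Q)\times_Bs(\Omega)\cong B\times E. \qquad∎$$

## 6. Classification and isotopy

In this section $B$ is a finite-dimensional manifold, and $W=V\times E$. Note that $W\cong E$.

**Proposition 6.1.** *Let $M,N\subset E$ be cozero sets. Let $g_v$, $v\in V$, be the diffeomorphisms of $N$ given by Lemma 5.1 over a point. Let $f:B\times M\to N$ be smooth, with every $f_b$ a homotopy equivalence. Then there is a family of diffeomorphisms $\Phi_b:M\times W\to N\times W$ such that*
$$\operatorname{pr}_N\Phi_b(m,v,e)=g_v(f_b(m)).$$

*Proof.* Consider
$$\pi:B\times M\times V\to B\times N,\qquad\pi(b,m,v)=(b,g_v(f_b(m))).$$
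By Lemma 5.1, its source is the space of triples $(b,m,\gamma)$, where $\gamma$ is a smooth path in $N$ starting at $f_b(m)$. In these terms $\pi(b,m,\gamma)=(b,\gamma(1))$. Write
$$\gamma(t)=(1-t)f_b(m)+tn+\omega(t),\qquad n\in N,\ \omega\in V_0 .$$
The coordinates $(b,n,m,\omega)$ identify the source with an open set $Q\subset(B\times N)\times(E\times V_0)$, and $\pi$ with the projection.

*The map $\pi$ is locally trivial.* Let $B_0\times N_0$ be a convex coordinate neighbourhood of $(b_0,n_0)$. Let $v(b,m)$ and $w(n)$ be the developments of the paths
$$t\mapsto f_{b_0+t(b-b_0)}(m)\qquad\text{and}\qquad t\mapsto n_0+t(n-n_0).$$
Then
$$(m,\gamma)\longmapsto\big(m,\ t\mapsto g_{t\,w(n)}\,g_{(1-t)\,v(b,m)}(\gamma(t))\big)$$
maps the fibre over $(b_0,n_0)$ diffeomorphically onto the fibre over $(b,n)$. This map and its inverse are jointly smooth in all variables.

*The fibres are contractible.* For fixed $b$, the bundle projection $M\times V\to N$ restricts to $f_b$ on $M\times0$, so it is a homotopy equivalence. Its fibres are therefore nonempty and weakly contractible. By (F3) they are contractible.

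Since $E\times V_0\cong E$, Theorem 5.2 gives $Q\times E\cong B\times N\times W$ over $B\times N$. This is the required family. ∎

**Lemma 6.2.** *Let $\theta_c$ be a family of diffeomorphisms of $W$, parametrized by any manifold. Then the family $\theta_c\times\mathrm{id}_{s(W)}$ is isotopic to the identity.*

*Proof.* After an isotopy by translations, we may assume $\theta_c(0)=0$. Let $\mathrm{Rot}_\alpha$ be the rotation of $W\times W$ through the angle $\alpha$. For $0\le\alpha\le\pi/2$, the maps
$$(\theta_c\times\mathrm{id})\circ\mathrm{Rot}_\alpha\circ(\theta_c^{-1}\times\mathrm{id})\circ\mathrm{Rot}_{-\alpha}$$
form an origin-preserving isotopy from the identity to $\theta_c\times\theta_c^{-1}$.

Identify $W\times s(W)$ with $s(W)$. Apply this isotopy simultaneously to the pairs of coordinates $(0,1),(2,3),\dots$. By Lemma 2.4, this is an isotopy from the identity to
$$\theta_c\times\theta_c^{-1}\times\theta_c\times\theta_c^{-1}\times\cdots .$$
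The analogous isotopy for $\theta_c^{-1}$, applied to the pairs $(1,2),(3,4),\dots$, connects $\theta_c\times\mathrm{id}$ to the same family. ∎

**Lemma 6.3.** *Let $\varphi_b$ be a family of diffeomorphisms of an $E$-manifold $M$. If $\varphi_b\times\mathrm{id}_E$ is isotopic to the identity, then so is $\varphi_b$.*

*Proof.* By part (a) we may write $M=M'\times s(E)$. Use the operators of §3.1 with $E$ in place of $F$. For $t>0$ they give diffeomorphisms $\mathrm{id}\times T_t:M\times E\to M$. Conjugating $\varphi_b\times\mathrm{id}_E$ by these gives
$$\varphi_b^t(m,z)=(m',\ J_tx'+z-J_tR_tz),\qquad\text{where }(m',x')=\varphi_b(m,R_tz).$$
By Lemma 3.2 this formula is smooth for all real $t$, and it equals $\varphi_b$ for $t\le0$. The inverse is given by the same formula with $\varphi_b^{-1}$.

So $\varphi_b$ is isotopic to $\varphi_b^1$. The latter is conjugate to $\varphi_b\times\mathrm{id}_E$ by a fixed diffeomorphism, and hence is isotopic to the identity. ∎

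**Theorem 6.4.** *Let $M,N$ be $E$-manifolds.*

1. *Every continuous $f:B\times M\to N$ for which all $f_b$ are homotopy equivalences is homotopic to a family of diffeomorphisms.*
2. *Two families of diffeomorphisms that are homotopic as maps $B\times M\to N$ are isotopic.*

*Proof.* (1) By (R), write $M=M'\times W$ and $N=N'\times W$, with $M'$ and $N'$ cozero sets in $E$. By (F2) the core of $f$ is homotopic to a smooth map. Proposition 6.1 gives a family of diffeomorphisms with that map as its core, since $g_0=\mathrm{id}$.

(2) By (R) we may assume that $M$ and $N$ are cozero sets in $E$. Call the two families $\varphi_b^0$ and $\varphi^1_b$. By (F2) there is a smooth $f:B\times\mathbb R\times M\to N$ with $f_{b,i}=\varphi_b^i$ for $i=0,1$. Every $f_{b,t}$ is a homotopy equivalence. Proposition 6.1, over $B\times\mathbb R$, gives a family $\Phi_{b,t}$.

For $i=0,1$ define families of diffeomorphisms $M\times W\to N\times W$ by
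$$\Psi_b^i(m,v,e)=(g_v(\varphi_b^i(m)),v,e).$$
Replacing $g_v$ by $g_{tv}$ shows that $\Psi_b^i$ is isotopic to $\varphi_b^i\times\mathrm{id}_W$.

The maps $\Phi_{b,i}$ and $\Psi_b^i$ have the same $N$-component. So $\Phi_{b,i}(\Psi_b^i)^{-1}$ is a family of diffeomorphisms of $W$ parametrized by $B\times N$. By Lemma 6.2, its product with $\mathrm{id}_{s(W)}$ is isotopic to the identity. After taking products with $\mathrm{id}_{s(W)}$, we thus have isotopies
$$\varphi_b^0\times\mathrm{id}_W\sim\Psi_b^0\sim\Phi_{b,0}\sim\Phi_{b,1}\sim\Psi_b^1\sim\varphi_b^1\times\mathrm{id}_W .$$
Since $W\times s(W)\cong E$, Lemma 6.3 applied to $(\varphi_b^1)^{-1}\varphi_b^0$ completes the proof. ∎

*Proof of parts (c) and (d).* Taking $B$ to be a point in Theorem 6.4 gives (c) and the first assertion of (d).

Let $\mathcal H\subset C^\infty(M,M)$ be the diffeological monoid of smooth homotopy equivalences. By (F2), restricted to the relevant components, $S^{\mathcal D}\mathcal H\to\operatorname{Sing}\operatorname{hAut}(M)$ is a weak equivalence.

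By Theorem 6.4, the map $\operatorname{Diff}(M)\to\mathcal H$ is bijective on smooth free homotopy classes of maps from a point and from each sphere $S^k$. For any diffeological space $X$, these classes are naturally the free homotopy classes of maps into $|S^{\mathcal D}X|$; this follows from [Ki, Theorems 1.5, 4.8, 11.1 and 11.2].

Both $S^{\mathcal D}\operatorname{Diff}(M)$ and $S^{\mathcal D}\mathcal H$ are group-like simplicial monoids. For such a monoid and $k\geq1$, the set of free homotopy classes of maps from $S^k$ is naturally $\pi_0\times\pi_k$. Hence $S^{\mathcal D}\operatorname{Diff}(M)\to S^{\mathcal D}\mathcal H$ is a weak equivalence. ∎
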